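# Irreducible characters of orthosymplectic Yangians via GL(r, ℝ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $q$-character of every finite-dimensional irreducible representation of the Yangian of $\mathfrak{osp}_{M|2n}$, and more generally of every irreducible highest weight module with finite-dimensional weight spaces. The formula involves Kazhdan–Lusztig–Vogan polynomials of $GL(r,\mathbb R)$ when $M$ is even, and of its nonlinear double cover when $M$ is odd. The proof extends the spinorial and metaplectic $L$-operator of Isaev, Karakhanyan and Kirschner to an exact functor on Harish-Chandra modules.

## 1. Introduction

**Known results.** For ordinary Yangians and quantum loop algebras, character formulas of Kazhdan–Lusztig type are due to Arakawa [Ar] in type A, Nakajima [Na] and Varagnolo [Va] in types ADE, Fujita–Hernandez–Oh–Oya [FHOO] in type B, and Fujita–Qin [FQ] in type C. In super type A there are recent character formulas for finite $W$-superalgebras [W].

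The orthosymplectic Yangians were introduced in [AACFR]. Their finite-dimensional irreducible modules were classified for $M\le3$ by Molev and Ragoucy [M1, MR]. The general classification was conjectured in [MR, M2] and has just been proved in [Cl]. For quantum affine orthosymplectic superalgebras, Kwon, Lee and Okado [KLO] construct families of irreducible oscillator modules and relate them to finite-dimensional modules of ordinary quantum affine algebras. To our knowledge, no character formula for general irreducible modules of orthosymplectic Yangians was known.

**New results.** Theorem A gives an exact functor from Harish-Chandra modules to Yangian modules. It sends irreducibles to irreducibles or zero, with an explicit correspondence of parameters. Theorem B uses it to solve the irreducible character problem for all $M$ and $n$. The formula is an alternating sum, as Kazhdan–Lusztig formulas are; we do not give a positive combinatorial rule.

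**Origin of the ideas.** The starting point is [IKK]: a single oscillator $L$-operator solves the orthogonal and symplectic $RLL$ relations uniformly, and other representations arise from it by fusion. We show that a product of $r$ such operators is the image of a principal series of $GL(r,\mathbb R)$ or its cover. All composition factors of the product are then controlled by the real group.

Our resolvent formula is modelled on the type A constructions of Arakawa and Khoroshkin–Nazarov [Ar, KN]. A functor from $GL(r,\mathbb R)$ to graded Hecke algebras appears in [CT]. The change of rank in §6 follows super duality [CLW, KLO]. The use of distant zeros and poles is in the spirit of [HJ, FQ].

## 2. Statement of the results

### 2.1 The Yangian

Write $M=2m+\iota$ with $\iota\in\{0,1\}$. Put $\ell=m+n$ and $\kappa=M/2-n-1$. We assume $n\ge1$ or $M\ge3$.

Let $V=\mathbb C^{M|2n}$ have a homogeneous basis $v_a$ of parities $\bar a$. Its supersymmetric form pairs $v_a$ with $v_{a'}$, where $a'=M+2n+1-a$. Define $v^a$ by $(v^a,v_b)=\delta_{ab}$, and put $s_a=(-1)^{\bar a}$. Unless stated otherwise, the *sign sequence* $(s_1,\dots,s_\ell)$ is the standard one, $(-^n,+^m)$.

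Let $P$ be the super flip, and let $Q(v\otimes w)=(v,w)\sum_a v_a\otimes v^a$. The extended Yangian $X$ is generated by the coefficients of $T(u)=(t_{ab}(u))=1+O(u^{-1})$, subject to
$$R(u-v)T_1(u)T_2(v)=T_2(v)T_1(u)R(u-v),\qquad R(u)=1-\frac Pu+\frac Q{u-\kappa}.\tag{2.1}$$
We use the sign conventions of [M3]. The coproduct is $\Delta t_{ab}=\sum_c t_{ac}\otimes t_{cb}$. One has $T(u-\kappa)T^t(u)=c(u)$, a central group-like series, where $t$ is transposition with respect to the form. The Yangian is the subalgebra fixed by all twists $T(u)\mapsto f(u)T(u)$.

A *highest vector* is killed by $t_{ab}(u)$ for $a<b$ and is an eigenvector of each $t_{aa}(u)$, with eigenvalue $\lambda_a(u)$. Put
$$\Psi_a=\lambda_a/\lambda_{a+1},\qquad \kappa_a=\kappa-s_1-\dots-s_a\qquad(1\le a\le\ell).$$
Note that $|\kappa_a|\le\ell$. By [AMR, M1, M2, MR], an irreducible module $L(\lambda)$ of highest weight $\lambda$ exists exactly when
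$$\lambda_{(a+1)'}(u)=\lambda_{a'}(u)\,\Psi_a(u+\kappa_a)\qquad(1\le a<\ell+\iota).\tag{2.2}$$
Every finite-dimensional irreducible module is of this form. For any sign sequence, $c(u)$ acts on a highest vector by
$$c(u)=\lambda_1(u)\lambda_{1'}(u-\kappa).\tag{2.3}$$

Highest weights form a group under multiplication. Call $\lambda$ *normalized* if $\lambda_{1'}=1$; a twist always achieves this. By (2.2), normalized weights correspond bijectively to tuples $\Psi(\lambda)=(\Psi_1,\dots,\Psi_\ell)$. A normalized $L(\lambda)$ has finite-dimensional weight spaces exactly when $\lambda$ is rational (Lemma 7.1).

Let $h_a(u)$ be the diagonal entries in the Gauss decomposition $T=\mathsf F\mathsf H\mathsf E$. The *$q$-character* of a module $W$ is
$$\chi(W)=\sum_\zeta\dim W_\zeta\,[\zeta].$$
Here $W_\zeta$ is the generalized eigenspace of $(h_1(u),\dots,h_\ell(u))$ with eigenvalue $\zeta=(\zeta_1,\dots,\zeta_\ell)$, and $[\zeta][\zeta']=[\zeta\zeta']$. The remaining $h_a$ are determined by these and by $c(u)$ [FT]. We write $[\lambda]$ for $[(\lambda_1,\dots,\lambda_\ell)]$.

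If $\zeta_a=1+\zeta_a^{(1)}u^{-1}+\cdots$, put $\operatorname{wt}\zeta=\sum_a s_a\zeta_a^{(1)}\epsilon_a$. The *depth* of $\zeta$ is $-\operatorname{ht}(\operatorname{wt}\zeta)$, where $\operatorname{ht}$ is the linear form equal to $1$ on simple roots. Inside a highest weight module, depth is measured from the highest weight.

### 2.2 The real groups

If $\iota=0$, let $G_r=GL(r,\mathbb R)$ and $K=O(r)$.

If $\iota=1$, **we take $r$ even**. Let $K=\mathrm{Pin}(r)$, mapping onto $O(r)$ by conjugation in the Clifford algebra, and let $G_r$ be the corresponding double cover of $GL(r,\mathbb R)$. In this case all modules are assumed genuine. The choice of nonlinear double cover is immaterial, since the two choices are related by a twist with $\sqrt{\det}$.

A *block* is a pair $(k,z)\in\mathbb Z_{\ge0}\times\mathbb C$.

- If $k<2-\iota$, the block has size one and infinitesimal character $z$. It stands for the character $\operatorname{sgn}^k|\cdot|^z$.
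- If $k\ge2-\iota$, it has size two and infinitesimal character $(z,z')$, where $z'=z+k-1+\iota/2$. It stands for the relative discrete series with $\mathfrak{so}_2$-weights $\pm(k+\iota/2+2j)$, $j\ge0$.

A *parameter* $\gamma$ is a multiset of blocks of total size $r$. It has an infinitesimal character $\nu=(\nu_1,\dots,\nu_r)$. After ordering its blocks, it defines a Levi subgroup $G_\gamma$ and an irreducible $G_\gamma$-module $D_\gamma$.

For $\iota=1$, the module $D_\gamma$ is defined as follows. Let $G_\gamma^\circ$ be the preimage of the identity component of the linear Levi subgroup. The characters and the highest weight halves of the discrete series give a genuine $G^\circ_\gamma$-module $D^\circ_\gamma$. Suppose there are $2\beta$ blocks of size one. The lifts of the corresponding reflections anticommute, so Clifford theory gives
$$\operatorname{Ind}_{G_\gamma^\circ}^{G_\gamma}D^\circ_\gamma=D_\gamma^{\oplus2^\beta}\tag{2.4}$$
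with $D_\gamma$ irreducible.

Let $I_\gamma$ be the Harish-Chandra module obtained from $D_\gamma$ by normalized parabolic induction. We use three standard facts.

**(R1) Subquotient theorem** [Wa]. Every irreducible Harish-Chandra module is a subquotient of a principal series. By induction in stages, so is every $I_\gamma$. Let $\mathcal H_r$ be the category of subquotients of finite sums of principal series.

**(R2) Langlands classification** ([V1]; [AH, RT] for the cover). The irreducible modules $Z_\gamma$ are indexed by the parameters. The finite set of parameters with a given $\nu$ has a partial order such that $I_\gamma$ contains $Z_\gamma$ once, and its other composition factors are $Z_{\gamma'}$ with $\gamma'<\gamma$.

**(R3) Kazhdan–Lusztig–Vogan theory.** Write
$$[Z_\gamma]=\sum_{\gamma'}\mathsf{KL}(\gamma',\gamma)\,[I_{\gamma'}].$$
For regular $\nu$, these integers are signed values at $1$ of the Kazhdan–Lusztig–Vogan polynomials. They are computed in [V2, ABV] for $\iota=0$, and by Renard and Trapa [RT] for $\iota=1$. For singular $\nu$ they follow by translation to the walls.

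### 2.3 Explicit data

Let $\mathbf n=(n_1,\dots,n_\ell)$ range over tuples of nonnegative integers with $n_a\le1$ whenever $s_a=1$. Put $|\mathbf n|=\sum n_a$ and
$$\mathsf m_{\mathbf n}(u)=\Big(1+\frac{1-s_an_a}{u+n_1+\dots+n_{a-1}}\Big)_{1\le a\le\ell}.$$
With $A_k=k+(2-\iota)\mathbb Z_{\ge0}$, define
$$\chi_{k,z}=\begin{cases}\displaystyle\sum_{|\mathbf n|\in A_k}[\mathsf m_{\mathbf n}(u+z)]&\text{for a block of size one},\\[3ex]\displaystyle\sum_{|\mathbf n|-|\mathbf n'|\in A_k}[\mathsf m_{\mathbf n}(u+z)\,\mathsf m_{\mathbf n'}(u+z')]&\text{for a block of size two}.\end{cases}$$
Set $\chi_\gamma=\prod_{(k,z)\in\gamma}\chi_{k,z}$.

The *reduced weight* of $\lambda$ is $\mu=(\lambda_a/c)_{a\le\ell}$. By (2.2) and (2.3), $\mu$ and $c$ determine $\lambda$.

Suppose $s_a\ne s_{a+1}$, and write $(\mu_a,\mu_{a+1})=(gA,gB)$ with $A,B$ coprime monic polynomials. The *odd reflection* at $a$ exchanges the two signs and replaces this pair by
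$$\big(g(u)B(u-s_a),\ g(u)A(u-s_a)\big).\tag{2.5}$$
It is an involution, and it preserves $\sum_a s_a\mu_a^{(1)}$.

For a parameter $\gamma$ and $j\ge1$, put
$$\mu^\gamma_j=\prod_{(k,z)\in\gamma,\ k\ge j}\frac{u+z}{u+z+1},\qquad c_\nu=\prod_{i=1}^r\frac{u+\nu_i+1}{u+\nu_i}.$$

**Theorem A.** *There is an exact functor $F$ from $\mathcal H_r$ to $X$-modules with the following properties.*

1. *$F(Z_\gamma)$ is zero or an irreducible highest weight module, and $c(u)$ acts on it by $c_\nu$.*
2. *$\chi(F(I_\gamma))=\chi_\gamma$.*
3. *Let $J\ge\max(2,m)$, with $J\ge k$ for all $(k,z)\in\gamma$. Let $\lambda$ be rational, with reduced weight $\mu$. Then $F(Z_\gamma)\cong L(\lambda)$ if and only if $c=c_\nu$ and odd reflections turn the tuple $(1^{J-m},\mu)$, with signs $(+^{J-m},-^n,+^m)$, into $(1^n,\mu^\gamma_J,\dots,\mu_1^\gamma)$, with signs $(-^n,+^J)$.*

Part 3 computes $\gamma$ from $\lambda$. Indeed $\sum_{(k,z)\in\gamma}k=-\sum_a s_a\mu^{(1)}_a$, which gives a valid $J$. The ratios $\mu^\gamma_{k+1}/\mu^\gamma_k$ give the blocks with $k\ge1$. Then $c_\nu$ gives those with $k=0$.

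### 2.4 The character formula

Write $\langle f\rangle_a$ for the $\ell$-tuple with $f$ in position $a$ and $1$ elsewhere. Define
$$\psi_a(u)=\begin{cases}\big\langle(u+n-a)^{-1}\big\rangle_a\ \big\langle\prod_{i=-\delta_{M,0}}^{n-a}(u+i)\big\rangle_n&\text{if }a<n,\\ \langle u\rangle_{\ell-1}\langle u^{-1}\rangle_\ell&\text{if }a=\ell-1\ge n\text{ and }\iota=0,\\ \langle u\rangle_a&\text{otherwise.}\end{cases}$$
By triangularity, the shifts $\psi_a(u+z)$ form a basis of the group of $\ell$-tuples of ratios of monic polynomials.

Let $\lambda\ne1$ be rational and normalized. Write $\Psi(\lambda)=p(u)/q(u)$, where $p$ and $q$ are products of basis elements with no common factor. Let $\rho$ be the largest $|z|$ that occurs. For an integer $N\ge1$, define a normalized weight $\phi_N$ by
$$\Psi(\phi_N)=q(u+N)/p(u-N).$$

Let $\mathrm{Tr}_{N,d}$ be the linear operator that keeps $[\zeta]$ if $\zeta$ has depth at most $d$ and all its zeros and poles lie in $|u|<N/2$. It discards all other terms. Let $C_0$ be the constant of (Y1) below, which depends only on the defining relations of $X$.

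**Theorem B.** *For every $N\ge1$ we have $L(\lambda\phi_N)\cong F(Z_\gamma)$ for some $r$ and $\gamma$, and $\gamma$ is computed by Theorem A(3). If $N>2\rho+2C_0d+5\ell$, then the part of $\chi(L(\lambda))$ of depth at most $d$ equals*
$$[\lambda]\cdot\mathrm{Tr}_{N,d}\Big([\lambda\phi_N]^{-1}\sum_{\gamma'}\mathsf{KL}(\gamma',\gamma)\,\chi_{\gamma'}\Big).\tag{2.6}$$
*If $L(\lambda)$ is finite-dimensional and its highest vector has $\mathfrak{osp}_{M|2n}$-weight $\omega$, then (2.6) with $d\ge2\operatorname{ht}\omega$ is its entire $q$-character.*

The ordinary character is obtained by applying $\operatorname{wt}$, up to an overall shift.

## 3. Facts about the Yangian

In §§3–5 the sign sequence is arbitrary. *Weights* are joint eigenvalues of the elements $s_at_{aa}^{(1)}$, $a\le\ell$. The series $t_{ab}$ has weight $\epsilon_a-\epsilon_b$, where $\epsilon_{a'}=-\epsilon_a$. Fix a linear form $\eta$ with $\eta(\epsilon_1)>\dots>\eta(\epsilon_\ell)>0$.

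For a series $y(u)=\sum_k y^{(k)}u^{-k}$, put $y[x^k]=y^{(k+1)}$, and extend linearly to polynomials in $x$.

**(Y1) Drinfeld relations** [FT, JLM, M3]. The algebra $X$ is generated by the commuting series $h_1,\dots,h_{\ell+1}$ and by the entries $e_j$ of $\mathsf E$ and $f_j$ of $\mathsf F$ attached to the simple roots. Written in modes, the relations include
$$\big[e_i[A],f_j[B]\big]=\delta_{ij}\,k_j[AB],\qquad h_a(u)f_j[A]h_a(u)^{-1}=f_j\big[g_{aj}(u-x)A(x)\big].$$
The second relation also holds for $e_j$, with $g_{aj}^{-1}$ in place of $g_{aj}$. Each $k_j$ is a nonzero constant times a ratio of two of the $h_a$, $a\le\ell+1$. Each $g_{aj}$ is rational with value $1$ at infinity. Let $C_0$ bound the moduli of the zeros and poles of all the $g_{aj}$.

Consequently, a common eigenvector of $h_1,\dots,h_{\ell+1}$ killed by all $e_j$ is a highest vector. The module it generates is spanned by monomials in the $f_j$ applied to it. In an irreducible highest weight module, only the multiples of the highest vector are killed by all $e_j$.

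**(Y2) Odd reflections** [M4, Lu]. When two adjacent opposite signs are exchanged, the highest weight of a finite-dimensional irreducible $Y(\mathfrak{gl}_{m|n})$-module changes by the rule (2.5).

The same rule holds for an irreducible highest weight $X$-module $L$ with finite-dimensional weight spaces. To see this, note that the $t_{ab}$ with $a,b\le\ell$ satisfy the relations of $Y(\mathfrak{gl}_{m|n})$. Let $L^{\rm top}$ be the sum of the weight spaces whose coordinate sum is maximal. It is killed by $e_\ell$, so it is irreducible over $Y(\mathfrak{gl}_{m|n})$ by (Y1). Its highest vector for any ordering of $1,\dots,\ell$ is a highest vector of $L$ for that ordering. We use this only when $L^{\rm top}$ is finite-dimensional.

**(Y3) Symmetries.** The anti-automorphism $t_{ab}\mapsto(-1)^{\bar a\bar b+\bar b}t_{ba}$ [M3] defines a restricted duality. It fixes each $L(\lambda)$ with finite-dimensional weight spaces and reverses tensor products.

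The map $\theta:T(u)\mapsto T^t(-u)$ is an automorphism that reverses the coproduct. This follows by transposing (2.1) and using that $R(u)R(-u)$ is scalar. Twisting by $\theta$ preserves highest vectors and depth, and replaces $\lambda_a(u)$ by $\lambda_{a'}(-u)$.

**Lemma 3.1.** *Modulo terms that strictly raise $\eta$ in the first tensor factor, $\Delta h_a\equiv h_a\otimes h_a$ and $\Delta e_j\equiv1\otimes e_j$. In particular, $\chi$ is multiplicative.*

*Proof.* We have $\Delta T=\mathsf F_1\mathsf H_1(\mathsf E_1\mathsf F_2)\mathsf H_2\mathsf E_2$, with subscripts denoting the tensor factors. Let $\mathsf E_1\mathsf F_2=\mathsf F'\mathsf H'\mathsf E'$ be the Gauss decomposition. Its entries lie in the subalgebra of terms that do not lower $\eta$ in the first factor. The strictly raising terms form an ideal of this subalgebra.

Modulo that ideal, $\mathsf E_1\equiv1$, so $\mathsf H'\equiv\mathsf E'\equiv1$. Now use $\Delta\mathsf H=\mathsf H_1\mathsf H'\mathsf H_2$ and $\Delta\mathsf E=\mathsf H_2^{-1}\mathsf E'\mathsf H_2\mathsf E_2$. ∎

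The same proof applies to a product of two upper left $\ell\times\ell$ corners.

## 4. The functor

### 4.1 Oscillators

Let $\mathcal C_r$ be generated by elements $x_i(v)$, $1\le i\le r$, linear in $v\in V$ and of the same parity as $v$, with relations
$$x_i(v)x_j(w)+(-1)^{|v||w|}x_j(w)x_i(v)=\delta_{ij}(v,w).$$
Put $x_{ia}=x_i(v_a)$, $\partial_{ia}=x_i(v^a)$ and $\Omega_{ij}=\sum_ax_{ia}\partial_{ja}$. The relations give
$$\Omega_{ii}=\kappa+1,\qquad[\Omega_{ij},x_k(v)]=\delta_{jk}x_i(v)-\delta_{ik}x_j(v).\tag{4.1}$$

Let $\mathcal P_r$ be the Fock space created by the $x_{ia}$, $a\le\ell$, from a vacuum killed by the $\partial_{ia}$, $a\le\ell$. Put $\mathcal S_r=\mathcal P_r\otimes\Delta_r$. Here $\Delta_r=\mathbb C$ if $\iota=0$. If $\iota=1$, then $\Delta_r$ is an irreducible module for $r$ gamma matrices $\Gamma_i$, and $x_i(v_{\ell+1})$ acts by $(-1)^{\deg}\otimes\Gamma_i/\sqrt2$.

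The $\mathcal C_r$-module $\mathcal S_r$ is irreducible, with only scalar endomorphisms. The group $K$ acts on it locally finitely, rotating the index $i$. For $i\ne j$, the element $E_{ij}-E_{ji}\in\mathfrak{so}_r$ acts by $\Omega_{ij}$.

The next lemma is [IKK, Propositions 1 and 2]; see [FIKK] for the super case.

**Lemma 4.1.** *For $r=1$, the matrix $\mathsf L(u)=(\delta_{ab}+u^{-1}\partial_ax_b)$ satisfies (2.1), with $c(u)=(u+1)/u$.*

*Proof.* Put $C=(\partial_ax_b-\frac12\delta_{ab})$. The oscillator relations give
$$C^t=-C,\qquad[C_1,C_2]=[P-Q,C_2],\qquad C^2=\kappa C+\tfrac{2\kappa+1}4.$$
The first identity gives $Q(C_1+C_2)=(C_1+C_2)Q=0$. For $T(u)=u+C$, the difference of the two sides of (2.1) is therefore
$$[C_1,C_2]-[P,C_2]+\frac{[Q,(u-v)C_2-C_2^2]}{u-v-\kappa}=0.$$
Finally, $u\mathsf L(u)=u+\frac12+C$, and $(u-\kappa+\frac12+C)(u+\frac12-C)=(u+1)(u-\kappa)$. ∎

### 4.2 Definition and parabolic induction

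Let $\tilde E$ be the $r\times r$ matrix with entries $E_{ij}-\frac{r-1}2\delta_{ij}\in U(\mathfrak{gl}_r)$. Define
$$F(Z)=(Z\otimes\mathcal S_r)^K,\qquad t_{ab}(u)=\delta_{ab}+\sum_{i,j}\big((u+\tilde E)^{-1}\big)_{ij}\otimes\partial_{ia}x_{jb}.\tag{4.2}$$
The coefficients of these series are $K$-invariant, so they act on $F(Z)$, naturally in $Z$. The functor $F$ is exact because $K$ is compact.

For $a\le\ell$ we have $t_{aa}^{(1)}=r-s_an_a$, where $n_a=\sum_ix_{ia}\partial_{ia}$ is a number operator. Since $Z$ is admissible, the part of $F(Z)$ of any fixed total oscillator degree is finite-dimensional.

**Lemma 4.2.** *Let $I$ be obtained by normalized induction from a module $D$ of the Levi factor $G'$ of a block lower triangular parabolic. Let $B_1,\dots,B_t$ be the sets of indices of the diagonal blocks. Evaluation at $1$ identifies $F(I)$ with $(D\otimes\mathcal S_r)^{K\cap G'}$. Under this identification,*
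$$T(u)=T^{[1]}(u)\cdots T^{[t]}(u),$$
*where $T^{[s]}$ is given by (4.2) for $\mathfrak{gl}_{|B_s|}$ and the oscillators indexed by $B_s$.*

*Proof.* The identification is Frobenius reciprocity. For $i\ne j$ put $Y_{ij}=E_{ij}-E_{ji}+\Omega_{ij}$. Call a column $w=(w_1,\dots,w_r)$ of elements of $I\otimes\mathcal S_r$ *covariant* if
$$Y_{ij}w_k=\delta_{jk}w_i-\delta_{ik}w_j.$$
For $y\in F(I)$, the column $(x_{jb}y)_j$ is covariant by (4.1). If $w$ is covariant, so is $\tilde Ew$.

Let $w$ be covariant, and let $\operatorname{ev}$ denote evaluation at $1$. Take $i\in B_s$, and let $r_<$ and $r_>$ count the indices before and after $B_s$. There are three cases.

- If $j$ precedes $B_s$, then $\operatorname{ev}E_{ij}=0$.
- If $j\in B_s$, then $\operatorname{ev}E_{ij}=\big(E_{ij}+\frac{r_<-r_>}2\delta_{ij}\big)\operatorname{ev}$, by the normalization of induction.
- If $j$ follows $B_s$, then $\operatorname{ev}E_{ji}=0$. Covariance gives $\operatorname{ev}(E_{ij}w_j)=\operatorname{ev}w_i-\Omega_{ij}\operatorname{ev}w_j$.

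The scalar terms in $\operatorname{ev}(\tilde Ew)_i$ add up to
$$\frac{r_<-r_>}2+r_>-\frac{r-1}2=-\frac{|B_s|-1}2.$$
Hence
$$\operatorname{ev}(\tilde Ew)=(\tilde E'-\Omega^+)\operatorname{ev}w.\tag{4.3}$$
Here $\tilde E'$ is the block diagonal matrix made of the matrices $\tilde E$ of the blocks, and $\Omega^+$ is the part of $(\Omega_{ij})$ strictly above the diagonal blocks.

Iterate (4.3), and put $\mathsf G=(u+\tilde E')^{-1}$. Then $t_{ab}(u)$ becomes
$$\delta_{ab}+\sum_{i,j}\partial_{ia}\big(\mathsf G+\mathsf G\Omega^+\mathsf G+\mathsf G\Omega^+\mathsf G\Omega^+\mathsf G+\cdots\big)_{ij}\,x_{jb}.$$
Substituting $\Omega_{ij}=\sum_cx_{ic}\partial_{jc}$ gives the $(a,b)$ entry of
$$1+\sum_{k\ge1}\ \sum_{i_1<\dots<i_k}(T^{[i_1]}-1)\cdots(T^{[i_k]}-1).$$
This is the asserted product. ∎

For a block of size two, put $W_{k,z}=F(D)$, where $D$ is the discrete series. For a block of size one, let $W_{k,z}$ be the part of $\mathcal S_1$ with degree in $A_k$, with the action $\mathsf L(u+z)$.

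If $\iota=0$, Lemma 4.2 gives $F(I_\gamma)\cong\bigotimes_{(k,z)\in\gamma}W_{k,z}$. If $\iota=1$, it gives
$$F(I_\gamma)^{\oplus2^\beta}\cong\Big(\bigotimes_{(k,z)\in\gamma}W_{k,z}\Big)^{\oplus2^\beta}.\tag{4.4}$$

To check (4.4), use (2.4). The left side is the space of invariants in $D^\circ_\gamma\otimes\mathcal S_r$ of the $\mathfrak{so}_2$'s of the blocks. Only the parts of even degree of the algebras $\mathcal C_{|B_s|}$ are involved. Over these subalgebras, $\mathcal S_r$ is a sum of $2^\beta$ copies of $\bigotimes_s\mathcal S_{|B_s|}$. This is the usual restriction rule for spinors: $\mathcal S_r$ is a graded tensor product of copies of $\mathcal S_2$, and for each pair of blocks of size one, $\mathcal S_2$ restricts to two copies of $\mathcal S_1\otimes\mathcal S_1$.

For a principal series all blocks have size one. So Lemma 4.1 shows that (2.1) holds on its image under $F$, with $c(u)=c_\nu$. By exactness and (R1), $F$ takes $\mathcal H_r$ to $X$-modules.

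### 4.3 Proof of Theorem A(1)

Let $Z$ be irreducible, and put $\mathcal A=U(\mathfrak{gl}_r)\otimes\mathcal C_r$. Take $0\ne y\in F(Z)$. Then $\mathcal Ay$ is stable under $\mathcal A$ and $K$. It therefore equals $Z'\otimes\mathcal S_r$ for a nonzero submodule $Z'$ of $Z$, so $Z'=Z$. Averaging over $K$ gives $\mathcal A^Ky=F(Z)$.

Let $\mathcal I=\sum\mathcal AY_{ij}$; this left ideal kills $F(Z)$. Let $\mathcal B$ be generated by the coefficients of (4.2) and by the elements $\operatorname{tr}\tilde E^k$. The latter are central and act by scalars. It suffices to prove
$$\mathcal A^K\subset\mathcal B+\mathcal I.$$

Filter $\mathcal A$ by $\deg E_{ij}=3$ and $\deg x_i(v)=1$. The symbol of $Y_{ij}$ is $E_{ij}-E_{ji}$. Modulo these symbols, $\operatorname{gr}\mathcal A$ becomes
$$S(\mathfrak{gl}_r/\mathfrak{so}_r)\otimes\Lambda(\mathbb C^r\otimes V),$$
with $\Lambda$ the super exterior algebra. In this algebra the matrix $E$ is symmetric.

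By the first fundamental theorem for $O(r)$, the invariants are spanned by complete contractions of indices. Each contraction is a product of closed chains $\operatorname{tr}E^k$ and open chains $\sum_{i,j}x_i(v)(E^k)_{ij}x_j(w)$. These chains are symbols of elements of $\mathcal B$. The inclusion follows by induction on the degree, averaging over $K$ at each step.

Thus $F(Z)$ is irreducible or zero. If it is nonzero, it has a weight space on which $\eta$ is maximal. A common eigenvector of the $h_a$ in that space is a highest vector. ∎

## 5. Proof of Theorem A(2)

By §4.2 and Lemma 3.1, it suffices to prove $\chi(W_{k,z})=\chi_{k,z}$.

**Size one.** Consider a matrix with entries $\delta_{bc}+\partial_bw^{-1}x_c$, for $a\le b,c\le\ell$, where $w$ commutes with these oscillators. The Schur complement of its $(a,a)$ entry has entries
$$\delta_{bc}+\partial_b(w+x_a\partial_a)^{-1}x_c.$$
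Apply this repeatedly to $\mathsf L(u)$, using $\partial_ax_a=1-s_an_a$. It shows that $(h_a(u))_{a\le\ell}$ acts by $\mathsf m_{\mathbf n}(u)$ on the monomial with occupation numbers $\mathbf n$. This proves the formula.

**Size two.** Let $D^-$ be the highest weight half of the discrete series. Then $W_{k,z}=(D^-\otimes\mathcal S_2)^{\mathfrak{so}_2}$.

We need only the corner $(t_{ab})_{a,b\le\ell}$. It acts on $D^-\otimes\mathcal P_2$, and it commutes with the diagonal action of $\mathfrak{gl}_2$ given by
$$E_{ij}+\Omega'_{ij},\qquad\Omega'_{ij}=\sum_{a\le\ell}x_{ia}\partial_{ja}.$$
Its formula is invariant under complex changes of basis of $\mathbb C^2$. So we may assume that the generator of $\mathfrak{so}_2$ is $H=E_{11}-E_{22}$. Then $D^-$ is the irreducible Verma module of highest weight $(z-\frac12,z'+\frac12)$.

Identify $D^-$ with $\mathbb C[y]$ so that $E_{12}=d/dy$. The operator $e=E_{12}+\Omega'_{12}$ is conjugate to $d/dy$ by $\exp(-y\Omega'_{12})$. It is therefore surjective and locally nilpotent, and evaluation at $y=0$ identifies $\ker e$ with $\mathcal P_2$.

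For $\xi\in\ker e$ and $b\le\ell$, the column $w_i=x_{ib}\xi$ satisfies $ew_1=0$ and $ew_2=w_1$. Multiplication by $\tilde E$ preserves these two conditions. As in Lemma 4.2, they imply
$$\operatorname{ev}(\tilde Ew)=\begin{pmatrix}z&-\Omega'_{12}\\0&z'\end{pmatrix}\operatorname{ev}w.$$
Hence the corner acts on $\ker e$ as the product of the corners of $\mathsf L(u+z)$ and $\mathsf L(u+z')$. By Lemma 3.1, the eigenvalues of the $h_a$ there are $\mathsf m_{\mathbf n}(u+z)\mathsf m_{\mathbf n'}(u+z')$. The corresponding $H$-weight is $|\mathbf n|-|\mathbf n'|-k-\iota/2$.

The map $e^j$ identifies $\ker e^{j+1}/\ker e^j$ with $\ker e$, and it raises the $H$-weight by $2j$. If $\iota=0$, then $W_{k,z}$ is the part of $D^-\otimes\mathcal P_2$ of $H$-weight $0$. If $\iota=1$, it is the sum of the parts of weights $\pm\frac12$. In both cases we obtain exactly the pairs with $|\mathbf n|-|\mathbf n'|\in A_k$, each once. ∎

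## 6. Highest weights

Write $F_{\mathbf s}$ for the functor attached to a sign sequence $\mathbf s$, with $\iota$ fixed. Permuting $\mathbf s$ only relabels the basis of $V$.

**Lemma 6.1.** *Let $Z$ be irreducible, and let $\mathbf s'=(s_0,\mathbf s)$. Then $F_{\mathbf s}(Z)$ is nonzero with reduced weight $\mu$ if and only if $F_{\mathbf s'}(Z)$ is nonzero with reduced weight $(1,\mu)$.*

*Proof.* The space $F_{\mathbf s}(Z)$ is the kernel of the new number operator $n_0$ on $F_{\mathbf s'}(Z)$. By (4.2), the old $t_{ab}$ act on it as before. On both spaces, $c=c_\nu$.

The $f_j$ do not decrease $n_0$. So this kernel is nonzero exactly when it contains the highest vector $\xi$ of $F_{\mathbf s'}(Z)$. In that case $\xi$ is also its highest vector.

If $n_0\xi=0$, then each $x_{j0'}$ kills $\xi$, because it is a multiple of $\partial_{j0}$. Thus $\lambda_{0'}=1$, and (2.3) gives $\lambda_0=c$. Conversely, if $\lambda_0=c$, comparing coefficients of $u^{-1}$ gives $n_0\xi=0$. ∎

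**Proof of Theorem A(3).** Fix $\nu$. First take the sequence $(+^J)$, with $J\ge2$ at least as large as every $k$ in every parameter of infinitesimal character $\nu$.

In $\chi_{k,z}$, the form $\eta$ is maximal on exactly one term. It is given by $\mathbf n=(0^{J-k},1^k)$, together with $\mathbf n'=0$ for a block of size two. Hence $F(I_\gamma)$ has a composition factor with reduced weight $(\mu^\gamma_J,\dots,\mu^\gamma_1)$.

By Theorem A(1) and (R2), this factor is $F(Z_{\pi(\gamma)})$ for some $\pi(\gamma)\le\gamma$. The reduced weight and $\nu$ determine $\gamma$, so $\pi$ is injective. An injective self-map of a finite poset with $\pi(\gamma)\le\gamma$ for all $\gamma$ is the identity. So the factor is $F(Z_\gamma)$.

Lemma 6.1 now lets us pass to any $J$ allowed in the theorem, and then prepend $n$ minus signs. For the sequence $(-^n,+^J)$, the reduced weight is therefore $(1^n,\mu_J^\gamma,\dots,\mu^\gamma_1)$. Pass to $(+^{J-m},-^n,+^m)$ by (Y2), and apply Lemma 6.1 to the first $J-m$ signs. ∎

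We return to the standard sequence. Say that $\lambda$ has *length $r$* if $L(\lambda)$ is a subquotient of a tensor product of $r$ modules $W_{k,z}$ of size one. Shifts of $u$ preserve length. If $\lambda$ and $\lambda'$ have lengths $r$ and $r'$, then $\lambda\lambda'$ has length $r+r'$.

Suppose $\iota r$ is even. By §4 and (R1), the weights of length $r$ are exactly the highest weights of the nonzero $F(Z_\gamma)$ for $G_r$.

**Lemma 6.2.** *Put $\sigma_a=1$ for $a<\ell$, and $\sigma_\ell=1-\iota/2$. Let $y_a$ be the normalized weight with*
$$\Psi(y_a)=\psi_a(u+\sigma_a)/\psi_a(u).$$
*Then $y_\ell$ has length one. For $a<\ell$, the weight $y_a$ has a length $r$ with $\iota r$ even.*

*Proof.* In each case we exhibit a weight with $\mu_1=1$, which is normalized by (2.3). Its ratios $\Psi_b$ for $b<\ell$ are read from $\mu$. By (2.2), the last ratio is the unique solution of
$$c(u)\mu_\ell(u)=\Psi_\ell(u)\prod_{b<\ell+\iota}\Psi_b(u+\kappa_b).\tag{6.1}$$

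*Case $a=\ell$.* The vacuum of $W_{0,-\iota/2}$ has $\mu=(1,\dots,1)$ and $\Psi_\ell=(u+\sigma_\ell)/u$.

*Case $n\le a<\ell$.* Take $\gamma=\{(k,0)\}$ with $k=\ell-a$. By Theorem A(3), the first $a$ entries of $\mu$ are $1$ and the others are $u/(u+1)$. So $\Psi_a=(u+1)/u$.

Since $\kappa_a=k-1+\iota/2$, equation (6.1) gives $\Psi_\ell=1$ if the block has size two. If it has size one, that is, if $k=1$ and $\iota=0$, it gives $\Psi_\ell=u/(u+1)$.

*Case $a<n$.* Put $j=n-a$, and take $\gamma=\{(m+1,i):0\le i<j\}$. In the tuple of Theorem A(3), the last $m+1$ entries are $u/(u+j)$ and the others are $1$.

Entries equal to $1$ pass one another unchanged. It remains to move the first entry $u/(u+j)$ to the left across the minus signs. For $0\le i<j$, rule (2.5) reads
$$\Big(1,\ \frac{u+i}{u+j}\Big)\longmapsto\Big(\frac{u+i+1}{u+j},\ \frac{u+j+1}{u+j}\Big).$$
After $j$ steps the moving entry is $1$. Hence $F(Z_\gamma)\ne0$. Its reduced weight consists of $a$ entries $1$, then $j$ entries $\frac{u+j+1}{u+j}$, then $m$ entries $\frac u{u+j}$.

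Moreover,
$$c=\frac{u+j}u\cdot\frac{u+j+M/2}{u+M/2},$$
with the second factor omitted when $M=0$. We have $\kappa_n=M/2-1$ and $\kappa_a=\kappa_n-j$. Using (6.1), the only ratios different from $1$ are
$$\Psi_a=\frac{u+j}{u+j+1},\qquad\Psi_n=\frac{u+j+1}{u-\delta_{M,0}}.$$

In all three cases the result is $\psi_a(u+\sigma_a)/\psi_a(u)$. ∎

**Corollary 6.3.** *For every $N\ge1$, the module $L(\lambda\phi_N)$ is isomorphic to some $F(Z_\gamma)$.*

*Proof.* We have
$$\Psi(\lambda\phi_N)=\frac{p(u)}{p(u-N)}\cdot\frac{q(u+N)}{q(u)}.$$
By telescoping, each factor $\psi_a(u+z)$ of $p$ or $q$ contributes a product of $N/\sigma_a$ shifts of $y_a$. If $\iota=1$, the number $N/\sigma_\ell=2N$ is even. So $\lambda\phi_N$ has a length $r$ with $\iota r$ even. ∎

## 7. Removing the auxiliary factor

For a rational highest weight $\lambda$, let $\Sigma(\lambda)$ be the set of zeros and poles of all its components. Let $L_d$ be the part of $L(\lambda)$ of depth $d$.

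**Lemma 7.1.** *If $\lambda$ is rational, each $L_d$ is finite-dimensional. For $a\le\ell+1$, the operators $h_a(u)^{\pm1}$ on $L_d$ are rational, with poles within distance $C_0d$ of $\Sigma(\lambda)$. Conversely, if $L_1$ is finite-dimensional, then $\Psi(\lambda)$ is rational.*

*Proof.* Let $\Sigma_d$ be the closed $C_0d$-neighbourhood of $\Sigma(\lambda)$. We use induction on $d$, proving also that the $f_j(u)$ on $L_d$ are rational with poles in $\Sigma_d$. The claim for the $h_a$ on $L_0$ is clear.

Assume the claims for the $h_a$ on $L_d$ and for the $f_j$ on $L_{d-1}$. Choose a polynomial $A$ with roots in $\Sigma_d$ that clears the denominators of all $k_j(u)$ on $L_d$ and all $f_j(u)$ on $L_{d-1}$. For $v\in L_d$ and $B\in A\,\mathbb C[x]$, relation (Y1) gives
$$e_i[x^k]f_j[B]v=\pm f_j[B]e_i[x^k]v+\delta_{ij}k_j[x^kB]v=0.$$
By irreducibility, $f_j[B]v=0$. Thus $f_j(u)$ on $L_d$ has denominator $A$, and $L_{d+1}$ is finite-dimensional.

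For any polynomial $B$,
$$h_a(u)^{\pm1}f_j[B]v=f_j\big[g_{aj}(u-x)^{\pm1}B(x)\big]h_a(u)^{\pm1}v.$$
Reduce the expression in brackets modulo $A(x)$. The right side is then rational in $u$, with poles in $\Sigma_{d+1}$. This completes the induction.

For the converse, let $\xi$ be the highest vector. Then $f_j[A]\xi=0$ for some $A\ne0$. Applying the $e_j[x^k]$ shows that the eigenvalue of $A(u)k_j(u)$ on $\xi$ is a polynomial. This holds for every simple root, so $\Psi(\lambda)$ is rational. ∎

**Proposition 7.2.** *Let $\lambda,\phi$ be rational highest weights with $\operatorname{dist}(\Sigma(\lambda),\Sigma(\phi))>2C_0d+\ell$. Then $\chi(L(\lambda\phi))$ and $\chi(L(\lambda))\chi(L(\phi))$ agree up to depth $d$.*

*Proof.* Put $W=L(\lambda)\otimes L(\phi)$. We first show that $W$ has no highest vector of depth $d'$ with $1\le d'\le d$.

Suppose $w$ is one, with highest weight $\lambda\phi\zeta$. Let $w_0$ be the component of $w$ on which $\eta$ is smallest in the first factor. By Lemma 3.1, all $1\otimes e_j$ kill $w_0$. Hence $w_0=v\otimes\xi$, where $\xi$ is the highest vector of $L(\phi)$ and $v$ has depth $d'$. The same lemma gives $h_a(u)v=\lambda_a\zeta_av$.

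By Lemma 7.1, the zeros and poles of $\zeta_a$ for $a\le\ell+1$ lie within $C_0d$ of $\Sigma(\lambda)$. Since $\zeta$ satisfies (2.2), those of all its components lie within $C_0d+\ell$ of $\Sigma(\lambda)$.

Now twist by $\theta$, which exchanges the tensor factors, and repeat the argument. It shows that the zeros and poles of $\zeta_{a'}$ for $a\le\ell+1$ lie within $C_0d$ of $\Sigma(\phi)$. By the distance assumption, these $\zeta_{a'}$ equal $1$. Their $u^{-1}$ coefficients measure the weight of $w$ relative to the top weight. So $d'=0$, a contradiction.

It follows that a submodule of $W$ not containing the top vector vanishes in depths at most $d$. Otherwise its part of least depth would contain a highest vector. The same holds for $L(\phi)\otimes L(\lambda)$, which is the dual of $W$ by (Y3).

Let $U\subset W$ be generated by the top vector, and let $U'$ be its maximal proper submodule. Apply the last paragraph to $U'$ and to the dual of $W/U$. Both vanish in depths at most $d$. Since $U/U'\cong L(\lambda\phi)$ and $\chi$ is multiplicative, the result follows. ∎

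**Proof of Theorem B.** The first assertion is Corollary 6.3. By Theorem A and (R3),
$$\chi(L(\lambda\phi_N))=\sum_{\gamma'}\mathsf{KL}(\gamma',\gamma)\,\chi_{\gamma'}.$$

The zeros and poles of the $\psi_a$ have modulus at most $\ell$. So (2.2) gives
$$\Sigma(\lambda)\subset\{|u|\le\rho+2\ell\},\qquad\Sigma(\phi_N)\subset\{|u|\ge N-\rho-2\ell\}.$$
The bound on $N$ allows us to apply Proposition 7.2. Up to depth $d$,
$$[\lambda\phi_N]^{-1}\chi(L(\lambda\phi_N))=\big([\lambda]^{-1}\chi(L(\lambda))\big)\cdot\big([\phi_N]^{-1}\chi(L(\phi_N))\big).$$

By Lemma 7.1, the terms of the first factor of depth at most $d$ have all their zeros and poles in $|u|<N/2$. Those of the second factor have all their zeros and poles in $|u|>N/2$. So a product of two terms survives $\mathrm{Tr}_{N,d}$ only if the second term is $[1]$, and $[1]$ occurs there exactly once. This proves (2.6).

Finally, let $L(\lambda)$ be finite-dimensional. The Weyl group of $\mathfrak{so}_M\oplus\mathfrak{sp}_{2n}$ contains an element $w$ with $\operatorname{ht}\circ\,w=-\operatorname{ht}$. It negates every $\epsilon_a$, except possibly $\epsilon_\ell$ when $M$ is even and positive, and in that case $\operatorname{ht}\epsilon_\ell=0$. For every $\mathfrak{osp}_{M|2n}$-weight $\omega'$ of $L(\lambda)$, the element $w\omega'$ is also a weight. Therefore
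$$\operatorname{ht}(\omega-\omega')=\operatorname{ht}\omega+\operatorname{ht}(w\omega')\le2\operatorname{ht}\omega.$$
So every weight has depth at most $2\operatorname{ht}\omega$. ∎

## 8. An example

The smallest case shows how a finite-dimensional module emerges from infinite-dimensional ones. Take $M=0$, $n=1$ and $\Psi(\lambda)=(u-2)/u$. This is the two-dimensional module for $\mathfrak{sp}_2$. We use $N=1$. This is below the bound of Theorem B, but the factorization is already visible.

Here $\Psi(\phi_1)=(u+1)/(u-3)$ and $\gamma=\{(0,-3),(0,0)\}$. The module $Z_\gamma$ is a three-dimensional representation of $GL(2,\mathbb R)$, and $[Z_\gamma]=[I_\gamma]-[I_{\{(4,-3)\}}]$. Theorem A gives
$$\chi(L(\lambda\phi_1))=\chi_{0,-3}\,\chi_{0,0}-\chi_{4,-3}=\Big(\Big[\frac{u-2}u\Big]+[1]\Big)\sum_{j\ge0}\Big[\frac{u+1+2j}{u-3}\Big].$$
The first factor is the $q$-character of the two-dimensional module.
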